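\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introtheorem}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{setting}[theorem]{Setting}

\renewcommand{\qedsymbol}{$\blacktriangle$}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Mb}{\mathbb M}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Wc}{\mathcal W}
\newcommand{\on}{\mathbin{\upharpoonright}}
\newcommand{\sforces}{\Vdash^{*}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
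\DeclareMathOperator{\ssup}{ssup}
\DeclareMathOperator{\tr}{tr}

\title[Specializing trees]{Specializing trees at successors of singular cardinals of arbitrary cofinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From two supercompact cardinals and an inaccessible above them we construct a model in which $\kappa$ is a strong limit singular cardinal, $\kappa^+$-Aronszajn trees exist, and all of them are special. The cofinality of $\kappa$ can be prescribed in advance, and in particular can be uncountable.

No bound on the width of the trees is needed. In the model every tree of size $\kappa^+$ with no chain of size $\kappa^+$ is special, and every tree of size and height $\kappa^+$ has at most $\kappa^+$ cofinal branches.
\end{abstract}

\maketitle

\section*{Introduction}

A tree of height at most $\kappa^+$ is \emph{special} if it is the union of $\kappa$ antichains. This is the most robust reason for a tree to have no chain of size $\kappa^+$, and it is natural to ask whether it can be the only one. The \emph{special Aronszajn tree property} at $\kappa^+$ says that there are $\kappa^+$-Aronszajn trees and that all of them are special. It implies that there are no $\kappa^+$-Suslin trees.

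For regular $\kappa$ much is known. Baumgartner, Malitz and Reinhardt \cite{BMR} proved from $\mathrm{MA}_{\aleph_1}$ that every tree of size $\aleph_1$ with no uncountable chain is special, and Baumgartner \cite{Baum} showed that under PFA a tree of size and height $\aleph_1$ has at most $\aleph_1$ cofinal branches. Laver and Shelah \cite{LS} forced the special Aronszajn tree property at $\aleph_2$, and Golshani and Shelah \cite{GoSh} treated trees with large levels. Golshani and Hayut \cite{GH} obtained the property at the successors of all regular cardinals at once, and left open whether it can hold at the successor of a singular cardinal.

For singular $\kappa$ the known results point the other way. There may be no $\kappa^+$-Aronszajn trees at all \cite{MS}. However, Ben-David and Shelah \cite{BDS} showed that if $\kappa$ is a strong limit and $2^\kappa=\kappa^+$, then the existence of a special $\kappa^+$-Aronszajn tree implies that of a nonspecial one (see also \cite{BR1}). So at a strong limit the property requires a failure of the Singular Cardinals Hypothesis, and hence large cardinals. Brodsky and Rinot \cite{BR2} showed that Prikry forcing and its relatives add a $\kappa^+$-Suslin tree when $2^\kappa=\kappa^+$.

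We solve the problem of Golshani and Hayut in every cofinality, and obtain the analogues of both theorems on $\aleph_1$ quoted above.

\begin{introtheorem}
Suppose that $\kappa<\Lambda$ are supercompact, that there is an inaccessible cardinal above $\Lambda$, and that $\theta<\kappa$ is an infinite regular cardinal. There is a forcing extension in which $\kappa$ is a strong limit cardinal of cofinality $\theta$, $2^\kappa=\kappa^{++}$, there is a $\kappa^+$-Aronszajn tree, and
\begin{enumerate}
\item every tree of size $\kappa^+$ with no chain of size $\kappa^+$ is special;
\item every tree of size and height $\kappa^+$ has at most $\kappa^+$ cofinal branches.
\end{enumerate}
\end{introtheorem}

We specialize names for trees while $\kappa$ is still regular, then singularize $\kappa$, and finish with a forcing which adds no $\kappa$-sequences. The main points are the following.
\begin{itemize}
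\item The cofinality of $\kappa$ is changed without adding bounded subsets, by a variant of a forcing of Gitik \cite{Gitik86}. Its measures are built from a chain of master conditions, so that they contain sets added by the iteration. This way of anticipating a Prikry type forcing is due to D\v zamonja and Shelah \cite{DS} and to Cummings, D\v zamonja, Magidor, Morgan and Shelah \cite{CDMMS}.
\item Our analysis of branches works only at ordinals whose original cofinality is less than $\kappa$. The last forcing supplies a club of these by adding a sequence of generic objects alongside the singularizing sequence. Hayut and Unger \cite{HU} used a sequence of this kind to obtain stationary reflection.
\item The last forcing must not leave nonspecial trees behind. We build it from generic trees in the style of Tennenbaum \cite{Ten}, certain products of which are kept distributive throughout the iteration, much as a Suslin tree is preserved and then forced with in \cite{LT}. Different lengths of stem use different products, and none of the products is a subproduct of another.
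\end{itemize}

In \S\ref{prikry} we describe the singularizing forcing, and in \S\ref{prep} we list what is required of the model over which it is used. That model is defined in \S\ref{iteration} and analysed in \S\ref{generic} and \S\ref{verify}. The last forcing is the subject of \S\ref{threads}, and \S\ref{special} proves the theorem.

\subsection*{Notation}

A \emph{tree order} on a set of ordinals is a transitive relation, contained in $<$, in which the predecessors of each point are linearly ordered. A \emph{branch} of a tree order on a regular cardinal $\Lambda$ is a downward closed chain which is unbounded in $\Lambda$. A tree of size $\kappa^+$ in which each point has at most $\kappa$ predecessors is isomorphic to a tree order on $\kappa^+$. We write $\ssup Z$ for the least ordinal which includes $Z$.

In a forcing, $q\le p$ means that $q$ extends $p$. When we force with a product of trees, the higher nodes are the stronger ones. A forcing is of \emph{Prikry type} if it comes with a subordering $\le^*$ such that every condition has, for each statement, a $\le^*$-extension deciding that statement.

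\section{A long Prikry forcing}\label{prikry}

Let $\kappa$ be inaccessible and let $\theta<\kappa$ be regular. A \emph{stem} is an increasing sequence $t$ of ordinals below $\kappa$ whose length $|t|$ is less than $\theta$. Let $\Sigma_k$ be the set of stems of length $k$.

\begin{definition}
A \emph{measure system} of length $\lambda\le\theta$ is a family $\langle U(t,k) : |t|\le k<\lambda\rangle$ such that:
\begin{enumerate}
\item[(U1)] $U(t,k)$ is a $\kappa$-complete ultrafilter on $\Sigma_k$ concentrating on extensions of $t$;
\item[(U2)] if $|t|\le k\le l<\lambda$, then $Z\in U(t,l)$ if and only if $\{t'\in\Sigma_k : Z\in U(t',l)\}\in U(t,k)$;
\item[(U3)] if $|t|+1<\lambda$ and $E\subseteq\kappa$ is club, then $U(t,|t|+1)$ concentrates on stems with last entry in $E$.
\end{enumerate}
\end{definition}

Fix such a system, with $\lambda$ a limit ordinal. A property holds for \emph{almost all} $t'\supseteq t$ if, for each $k\in[|t|,\lambda)$, it holds on a set in $U(t,k)$. By (U1) and (U2), restriction of stems projects $U(t,l)$ onto $U(t,k)$. It follows that for each club $E$, almost all $t'\supseteq t$ have all their new entries in $E$.

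\begin{definition}
A condition in $\Mb_\lambda$ with \emph{root} $t$ is a set $A$ of stems of length less than $\lambda$, all extending $t$, such that $t\in A$, $A$ is closed under initial segments which extend $t$, and for each $t'\in A$ almost all $t''\supseteq t'$ are in $A$. The ordering is inclusion, and $A'\le^*A$ if in addition the roots agree. We write $t\sforces\varphi$ if some condition with root $t$ forces $\varphi$.
\end{definition}

If $t'\in A$, the extensions of $t'$ in $A$ form a condition. The intersection of fewer than $\kappa$ conditions with the same root is a condition.

\begin{lemma}\label{prikrylemma}
\begin{enumerate}
\item If almost all $t'\supseteq t$ are in $Z$, there is a condition $A\subseteq Z$ with root $t$.
\item If $|t|\le k<\lambda$, then $t\sforces\varphi$ if and only if $\{t'\in\Sigma_k: t'\sforces\varphi\}\in U(t,k)$.
\item Either $t\sforces\varphi$ or $t\sforces\neg\varphi$.
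\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Z^*$ be the set of $t'\supseteq t$ such that almost all $t''\supseteq t'$ are in $Z$. Then $t\in Z^*\subseteq Z$. By (U2) and completeness, almost all extensions of a member of $Z^*$ are in $Z^*$. Let $A$ consist of the $t'\supseteq t$ such that $t'\on i\in Z^*$ whenever $|t|\le i\le|t'|$. By projection and completeness $A$ is a condition.

(2) The forward direction is clear. Conversely, suppose that $Y\in U(t,k)$ and that each $t'\in Y$ is the root of a condition $A^{t'}$ forcing $\varphi$. By (U2) and (1) there is a condition $A$ with root $t$ whose members of length at least $k$ lie in $\bigcup_{t'\in Y}A^{t'}$. An extension of $A$ with a root of length at least $k$ is contained in some $A^{t'}$, so $A\Vdash\varphi$.

(3) Otherwise, by (2) and (1), there is a condition all of whose members are counterexamples. No extension of it decides $\varphi$.
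\end{proof}

So $\Mb_\lambda$ is of Prikry type, adds no bounded subsets of $\kappa$, and is $\kappa^+$-cc. The union $s$ of the roots in a generic filter is an increasing $\lambda$-sequence, cofinal in $\kappa$ and eventually in each ground model club. The filter consists of the conditions through which $s$ runs, and we denote the extension by $V[s]$. A statement $\varphi$ holds in $V[s]$ if and only if $s\on k\sforces\varphi$ for all large $k$. When $\lambda=\theta$, $\kappa$ becomes a strong limit cardinal of cofinality $\theta$.

\section{What the preparation provides}\label{prep}

\begin{setting}
Let $\theta<\kappa<\Lambda$ be regular. Partition $\Lambda$ into unbounded sets $S_i$ ($i\le\theta$) and $T^0_i,T^1_i$ ($i<\theta$), called \emph{sorts}. The sorts $S_i$ are \emph{wide} and the others are \emph{thin}. Fix $e:\Lambda\to\Lambda$ and $c:S_\theta\to\theta$ such that:
\begin{itemize}
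\item $e(\sigma)\le\sigma$, with equality on the thin sorts;
\item on each wide sort, $e$ takes every value unboundedly often;
\item on $S_\theta$, the pair $(e,c)$ takes every value unboundedly often.
\end{itemize}
\end{setting}

A \emph{forest} on $d\subseteq\Lambda$ is a tree order $\prec$ on $d$ such that if $\rho\prec\sigma$, then $\rho$ and $\sigma$ have the same sort and $\rho<e(\sigma)$. For $k<\theta$ let
\[
\Kc_k=\{S_\theta\}\cup\{S_i,T^1_i : i<k\}\cup\{T^0_i : k\le i<\theta\}.
\]
Note that $\Kc_k\subseteq\Kc_l$ only when $k=l$. Given a forest on $\Lambda$, let $\Rb_k$ be the full product of the trees $(K,\prec)$ for $K\in\Kc_k$, with the coordinatewise order $\preceq$.

A wide node $\sigma$ \emph{passes through} $\delta$ if $e(o)=\delta$ for some $o\preceq\sigma$. This $o$ is then the least node $\preceq\sigma$ which is at least $\delta$. A thin node passes through $\delta$ if it is at least $\delta$. A member of $\Rb_k$ passes through $\delta$ if all its entries do.

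\begin{observation}\label{denseclub}
Let $E\subseteq\Rb_k$ be dense and open, and let $\dot C_E$ name the set of $\delta$ such that the generic filter contains a member of $E$ with all entries less than $\delta$. This is a final segment of $\Lambda$. If $\tau$ passes through $\delta$ and forces $\delta\in\dot C_E$, then $\tau$ extends a member of $E$, and so $\tau\in E$.
\end{observation}

\begin{definition}
A \emph{system} is a family $\langle <_t\rangle$ of tree orders on $\Lambda$, indexed by the stems. It is \emph{safe} if for all $t$ and $k$, $\Rb_k$ forces that $<_t$ has no unbounded chain. It is \emph{coherent}, relative to a measure system of length $\theta$, if whenever $v\not<_t w$ we have $v\not<_{t'}w$ for almost all $t'\supseteq t$.
\end{definition}

\begin{theorem}\label{preparation}
Assume the hypotheses of Theorem \ref{main}, and let $\Theta$ be the least inaccessible above $\Lambda$. There is a forcing extension $V$ in which $\theta$ is regular, $\kappa$ is inaccessible, $\Lambda=\kappa^+$ and $2^\kappa=2^\Lambda=\Theta=\kappa^{++}$, and in which there are a forest on $\Lambda$ and a measure system of length $\theta$ with the following properties.
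\begin{enumerate}
\item[(A1)] Let $Z$ be a chain in a sort $K$, let $Y$ be disjoint from the downward closure of $Z$, and let $|Z|,|Y|<\kappa$. Then unboundedly many $\sigma\in K$ lie above all of $Z$ and above no member of $Y$. If $K$ is wide we may require $e(\sigma)$ to be any given $\delta\ge\ssup Z$, and if $K=S_\theta$ we may also prescribe $c(\sigma)$.
\item[(A2)] No $\Rb_k$ adds a $\kappa$-sequence of ordinals. Given $\Rb_k$-names $\dot C_k$ $(k<\theta)$ for clubs in $\Lambda$, there are unboundedly many $\delta$ such that, for all $k$, each $\tau\in\Rb_k$ passing through $\delta$ forces $\delta\in\dot C_k$.
\item[(A3)] $\Rb_k$ forces that the only branches of the forest are the generic ones, one in each $K\in\Kc_k$.
\item[(A4)] $\Rb_k$ forces that every tree order on $\Lambda$ has at most $\Lambda$ branches.
\item[(A5)] For each safe coherent system and each stem $t_0$ there are $F:\Lambda\to\kappa$ and $A\in\Mb_\theta$ with root $t_0$ such that $F(v)\ne F(w)$ whenever $t\in A$ and $v<_t w$.
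\end{enumerate}
\end{theorem}

The proof occupies the next three sections. The last two sections use only the statement.

\section{The main iteration}\label{iteration}

Let $V^-$ satisfy the hypotheses, and let $\ell:\kappa\to V_\kappa$ be a Laver function \cite{Laver}. Following Gitik and Shelah \cite{GiSh}, let $\Lb$ be the following Easton support iteration of Prikry type forcings, of length $\kappa$. Suppose that $\alpha>\theta$ is inaccessible, $\ell[\alpha]\subseteq V_\alpha$ and $\ell(\alpha)=(\dot Q,\mu)$, where $\mu$ is an ordinal and $\dot Q$ is an $\Lb_\alpha$-name for a Prikry type forcing with ${<}\alpha$-closed $\le^*$. Then we force with $\dot Q$ at stage $\alpha$. All other stages are trivial.

We use the standard facts about such iterations \cite[\S6.3]{GitikH}. The iteration and its tails are of Prikry type, and a tail whose nontrivial stages all lie above $\mu$ adds no subsets of $\mu$. Moreover $\Lb\subseteq V_\kappa$ is $\kappa$-cc. Let $g$ be $\Lb$-generic, and work in $V_0=V^-[g]$. There $\theta$ is regular, $\kappa$ is inaccessible, $\Lambda$ is supercompact and $\Theta$ is the next inaccessible.

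\begin{definition}
A \emph{side condition} is a set $N\subseteq\Theta$ such that $\alpha_N=N\cap\Lambda$ is a Mahlo cardinal in $(\kappa,\Lambda)$ and $|N|$ is less than the next Mahlo cardinal. A family of side conditions is \emph{aligned} if $N\cap N'$ is an initial segment of $N$ whenever $N,N'$ are in the family and $\alpha_N\le\alpha_{N'}$.
\end{definition}

As in \cite{Neeman}, the side conditions will preserve one cardinal, $\Lambda$, and collapse those between it and $\Theta$. By recursion we define posets $\Pb_\eta$ for $\Lambda\le\eta\le\Theta$, and $\Pb_\gamma$-names $\langle <^\gamma_t\rangle$ for systems for $\Lambda\le\gamma<\Theta$.

\begin{definition}\label{conditions}
A condition $p\in\Pb_\eta$ consists of the following objects, all of size less than $\kappa$:
\begin{enumerate}
\item an aligned family $\Nc^p$ of side conditions contained in $\eta$;
\item a forest $\prec^p$ on a set $d^p\subseteq\Lambda$;
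\item a set $\supp p\subseteq[\Lambda,\eta)$ and, for $\gamma\in\supp p$, a set of stems $a^p_\gamma$ and a partial function $f^p_\gamma$ from $\Lambda$ to $\kappa$.
\end{enumerate}
To form $p\on\gamma$, replace each $N$ by $N\cap\gamma$ and discard the coordinates from $\gamma$ on. We require that for each $\gamma\in\supp p$:
\begin{enumerate}
\item[(4)] $p\on\gamma\in\Pb_\gamma$, and $p\on\gamma\Vdash v\not<^\gamma_t w$ whenever $t\in a^p_\gamma$ and $f^p_\gamma(v)=f^p_\gamma(w)$.
\end{enumerate}
We let $q\le p$ if each component of $q$ includes the corresponding component of $p$, and $\prec^q$ induces $\prec^p$ on $d^p$.
\end{definition}

Already $\Pb_\Lambda$ adds a forest on $\Lambda$, so safety makes sense at each stage. For $\eta<\Theta$ we have $|\Pb_\eta|<\Theta$. So we can arrange that each nice $\Pb_\eta$-name for a family of relations on $\Lambda$ indexed by the stems is listed at $\Theta$ many stages $\gamma\ge\eta$. We let $\langle<^\gamma_t\rangle$ name the family listed at $\gamma$ if it is a safe system, and the family of empty relations otherwise.

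\begin{lemma}\label{basic}
Let $\Lambda\le\gamma\le\eta\le\Theta$ and $p\in\Pb_\eta$.
\begin{enumerate}
\item The union of a directed set of fewer than $\kappa$ conditions is a condition.
\item Adding to $\Nc^p$ fewer than $\kappa$ truncations $N\cap\xi$, where $N\in\Nc^p$ and $\xi\ge\Lambda$, gives a condition.
\item If $q\in\Pb_\gamma$ and $q\le p\on\gamma$, then the componentwise union $q\cup p$ extends $q$ and $p$, and $(q\cup p)\on\gamma=q$. So $\Pb_\gamma$ is a complete suborder of $\Pb_\eta$.
\item $\Pb_\Theta$ is $\Theta$-cc.
\end{enumerate}
\end{lemma}

\begin{proof}
Each instance of clause (4) of Definition \ref{conditions} persists when $p\on\gamma$ is strengthened. This gives (1), and reduces (2) and (3) to alignment. Truncating a member of an aligned pair leaves it aligned. If $N'\subseteq\gamma$ is aligned with $N\cap\gamma$, then it is aligned with $N$, since $N'\cap N=N'\cap(N\cap\gamma)$ and $N\cap\gamma$ is an initial segment of $N$.

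For (4), let $p_\eta$ $(\eta<\Theta)$ be conditions. If $\eta>\Lambda$ has cofinality $\Lambda$, then $p_\eta\on\eta\in\Pb_{\eta'}$ for some $\eta'<\eta$. By Fodor's lemma there are $\eta<\zeta$ with $p_\eta\on\eta=p_\zeta\on\zeta$ and $p_\eta\in\Pb_\zeta$. Then $(p_\eta\on\eta)\cup p_\eta\le p_\zeta\on\zeta$, and (3) applies.
\end{proof}

\section{Generic conditions for the main iteration}\label{generic}

This section adapts the splitting argument of Laver and Shelah \cite{LS}; see \cite{BNG} for another treatment of that argument in terms of residues.

Fix $k<\theta$. Let $\Qb_\eta$ be the dense subset of $\Pb_\eta*\dot\Rb_k$ consisting of the pairs $(p,\tau)$ with all entries of $\tau$ in $d^p$. We put $(p,\tau)\on\gamma=(p\on\gamma,\tau)$. Lemma \ref{basic}(3) carries over, with $(q,\upsilon)\cup(p,\tau)=(q\cup p,\upsilon)$.

Fix a large $\chi$ with $V_\chi$ sufficiently elementary in the universe. A \emph{good model} is the range $M$ of an elementary embedding $V_{\bar\chi}\to V_\chi$, where $\bar\chi<\Lambda$, the critical point is sent to $\Lambda$, and $M$ contains the parameters of the construction. By Magidor's characterization of supercompactness \cite{Magidor}, each element of $V_\chi$ belongs to a good model.

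Fix a good $M$, and let $\alpha=M\cap\Lambda$. As $M$ is isomorphic to $V_{\bar\chi}$, each subset of $M\cap V_\Theta$ has the form $X\cap M$ with $X\in M$, and belongs to $M$ if its size is less than $\alpha$. Also $\alpha$ is Mahlo and $|M\cap\Theta|$ is the next inaccessible, so $M\cap\eta$ is a side condition for $\Lambda\le\eta\le\Theta$. Below, $\eta$ ranges over $M\cap[\Lambda,\Theta]$.

\begin{definition}
A condition $x=(p,\tau)\in\Qb_\eta$ is \emph{active} if $M\cap\eta\in\Nc^p$ and $\tau$ passes through $\alpha$ in $\prec^p$. A \emph{residue} of $x$ is an $r\in\Qb_\eta\cap M$ all of whose extensions in $M$ are compatible with $x$. The \emph{trace} $\tr(x)$ of an active $x$ consists of:
\begin{enumerate}
\item[(i)] the sets $N\cap M$, for $N\in\Nc^p$ with $\alpha_N<\alpha$;
\item[(ii)] the forest induced on $d^p\cap\alpha$, and the set of predecessors in $d^p\cap\alpha$ of each entry $\tau(K)$;
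\item[(iii)] the set $\supp p\cap M$, and the pairs $(a^p_\gamma,f^p_\gamma\on\alpha)$ for $\gamma$ in this set.
\end{enumerate}
A condition $(q,\upsilon)$ \emph{contains} $\tr(x)$ if the data in (i) and (iii) are included in the corresponding components of $q$, the forest in (ii) is induced by $\prec^q$, and each $\upsilon(K)$ exceeds all the ordinals in $d^p\cap\alpha$ and has exactly the recorded predecessors among them.
\end{definition}

Each condition in $M$ has an active extension, and extensions of active conditions are active. The trace belongs to $M$, and containing it is preserved by extension. The sets in (i) are truncations, so by adding them we can extend $x$, without changing its trace, to a condition containing $\tr(x)$.

Suppose that $(p,\tau)$ is active and $(p',\tau')\le(p,\tau)$. Then $(p',\tau)$ is active, has the same trace as $(p',\tau')$, and has every residue which $(p',\tau')$ has. So in the constructions below we can keep the second coordinate fixed, and take unions at limit stages.

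\begin{proposition}\label{mainprop}
For each $\eta\in M\cap[\Lambda,\Theta]$:
\begin{enumerate}
\item each active $x\in\Qb_\eta$ is \emph{$M$-generic}, that is, it forces the generic filter to meet $D\cap M$ for all dense $D\in M$;
\item active conditions in $\Qb_\eta$ with the same trace have a common residue.
\end{enumerate}
\end{proposition}

We need three lemmas. In the first two, $\gamma\in M$ and clause (1) is assumed to hold for $\Qb_\gamma$.

\begin{lemma}\label{equalize}
\begin{enumerate}
\item Each active $x\in\Qb_\gamma$ has a residue. If $x\le r\in M$, it has one below $r$.
\item Active $x,y\in\Qb_\gamma$ with a common residue have extensions with the same trace.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x$ had no residue, the members of $\Qb_\gamma\cap M$ incompatible with $x$ would form a set $D\cap M$ with $D\in M$ dense, contrary to genericity. If $x\le r\in M$, then any residue is compatible with $r$, and by elementarity the two have a common extension in $M$.

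(2) We build decreasing sequences $x_n,y_n$, starting from $x,y$, with common residues $r_n$. Some common extension of $r_n$ and $x_n$ contains $\tr(x_n)$, so by elementarity some extension of $r_n$ in $M$ does. Repeating this for $y_n$, we get $r\le r_n$ in $M$ containing both traces. By (1), choose $x_{n+1}\le x_n,r$ with a residue $r'\le r$, and then $y_{n+1}\le y_n,r'$ with a residue $r_{n+1}\le r'$. Restore the original second coordinates. Both $x_{n+1}$ and $y_{n+1}$ contain $\tr(x_n)$ and $\tr(y_n)$, so the unions of the two sequences have the same trace.
\end{proof}

Let $t$ be a stem and $v,w\in[\alpha,\Lambda)$. We say that $(p,\tau)$ and $(q,\upsilon)$ \emph{separate} $(\gamma,t,v,w)$ if one of the following holds.
\begin{enumerate}
\item[(S1)] For some $\rho<\alpha$, $p\on\gamma$ decides $\rho<^\gamma_t v$ and $q\on\gamma$ decides $\rho<^\gamma_t w$, with opposite truth values.
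\item[(S2)] For some $\beta<\alpha$, $q\on\gamma$ forces that $w$ has no $<^\gamma_t$-predecessor in $[\beta,\alpha)$.
\end{enumerate}

\begin{lemma}\label{split}
Active $x,y\in\Qb_\gamma$ with a common residue have extensions which have a common residue and separate $(\gamma,t,v,w)$.
\end{lemma}

\begin{proof}
A statement about $\Pb_\gamma$-names which is forced by $(p,\tau)$ is forced by $p$. Let $r$ be a common residue, and suppose that (S1) cannot be arranged. Let $\bar G\ni r$ be generic for $\Qb_\gamma\cap M$. Call an active condition \emph{possible} if it has a residue in $\bar G$. Any two possible conditions have a common residue. By Lemma \ref{equalize}(1), a possible condition has a possible extension in any given dense set.

Let $b$ be the set of $\rho<\alpha$ such that some possible extension of $y$ forces $\rho<^\gamma_t w$. If $\rho\in b$, then no possible extension of $y$ forces the opposite, since otherwise a possible extension of $x$ deciding $\rho<^\gamma_t v$ would give (S1). So for $\rho<\rho'$ in $b$, a single possible condition puts both below $w$. The member of $\bar G$ which decides $\rho<^\gamma_t\rho'$ must therefore force it.

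Thus $b$ is a chain in the order on $\alpha$ which $\bar G$ determines from the name $<^\gamma_t$. By safety, $V_{\bar\chi}$ satisfies that the collapse of $\Qb_\gamma$ adds no unbounded chain to this order. It is correct about this, since it contains all the relevant nice names. So some $r'\le r$ forces in $\Qb_\gamma\cap M$ that $b\subseteq\beta$, where $\beta<\alpha$.

Choose $y'\le y,r'$. Every extension of $y'$ has a residue below $r'$, so none forces $\rho<^\gamma_t w$ with $\rho\in[\beta,\alpha)$. Hence $x$ and $y'$ satisfy (S2), and they have a common residue.
\end{proof}

Call $x=(p,\tau)$ and $y=(q,\upsilon)$ a \emph{separated pair} if they are active, have the same trace, and separate every $(\gamma,t,v,w)$ with $\gamma\in\supp p\cap M$, $t\in a^p_\gamma$, $v\in\dom f^p_\gamma\setminus\alpha$ and $w\in\dom f^q_\gamma\setminus\alpha$.

\begin{lemma}\label{copy}
Let $x,y\in\Qb_\eta$ be a separated pair, and let $D\in M$ be open with $x\in D$. Then some member of $D\cap M$ is compatible with $y$.
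\end{lemma}

\begin{proof}
Write $x=(p,\tau)$ and $y=(q,\upsilon)$. We may assume that $x$ contains its trace. Choose a witness for each instance of separation. Let $I$ be the set of ordinals $\rho$ chosen for (S1), and let $\beta<\alpha$ exceed all the witnesses. The \emph{pattern} of $v$ at $(\gamma,t)$ in $p$ is the partial function on $I$ recording the decisions of $p\on\gamma$ about $\rho<^\gamma_t v$. Fewer than $\kappa$ patterns are involved, so the list of them, labelled by the pairs $(\gamma,t)$, is in $M$.

By elementarity there is $x'=(p',\tau')\in D\cap M$ containing $\tr(x)$ such that for each $\gamma\in\supp p\cap M$:
\begin{itemize}
\item $a^{p'}_\gamma=a^p_\gamma$;
\item if $v'\in\dom f^{p'}_\gamma\setminus\dom(f^p_\gamma\on\alpha)$, then $v'\ge\beta$, and for each $t\in a^p_\gamma$ the pattern of $v'$ at $(\gamma,t)$ in $p'$ is the pattern in $p$ of some $v\in\dom f^p_\gamma\setminus\alpha$.
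\end{itemize}
We build a common extension $(u,\upsilon)$ of $x'$ and $y$. Except for the forest relation, each component of $u$ is the union of those of $p'$ and $q$.

\emph{Side conditions.} Let $N'\in\Nc^{p'}$ and $N\in\Nc^q$. Then $N'\subseteq M$ and $\alpha_{N'}<\alpha$. If $\alpha_N\ge\alpha$, then $M\cap N$ is an initial segment of $M\cap\eta$, so $N'\cap N$ is an initial segment of $N'$. If $\alpha_N<\alpha$, then $N\cap M$ is an initial segment of $N$ which belongs to $\Nc^{p'}$ and has the same intersection with $N'$ as $N$ has. In both cases $N$ and $N'$ are aligned.

\emph{The forest.} The nodes of $d^{p'}$ keep their predecessors. For $K\in\Kc_k$ let $o_K$ be the least node of $d^q\setminus\alpha$ which is $\preceq^q\upsilon(K)$. As $y$ is active, $e(o_K)\ge\alpha$. A node $\sigma\in d^q\setminus\alpha$ keeps its predecessors outside $\alpha$. If $\sigma\succeq^q o_K$, its predecessors in $\alpha$ are the nodes $\preceq^{p'}\tau'(K)$. If there is no such $K$, they are the $\prec^{p'}$-downward closure of its predecessors in $d^q\cap\alpha$. Since $x'$ contains $\tr(y)$, this is a forest inducing both $\prec^{p'}$ and $\prec^q$, and in it $\tau'\preceq\upsilon$.

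\emph{Clause \textup{(4)}.} By induction on $\gamma$, $u\on\gamma$ is a condition extending $p'\on\gamma$ and $q\on\gamma$. Only coordinates $\gamma$ in both supports need attention. These lie in $\supp p\cap M$, so $a^{p'}_\gamma=a^q_\gamma$ and $f^q_\gamma\on\alpha\subseteq f^{p'}_\gamma$. The only new pairs consist of some $v'\in[\beta,\alpha)$ as above and some $w\in\dom f^q_\gamma\setminus\alpha$. Given $t\in a^q_\gamma$, take $v$ with the same pattern as $v'$. If $(\gamma,t,v,w)$ is separated by (S2), then $q\on\gamma\Vdash v'\not<^\gamma_t w$. If it is separated by (S1), then $u\on\gamma$ forces that some $\rho<v'$ is a predecessor of exactly one of $v'$ and $w$. Again $v'\not<^\gamma_t w$ is forced.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
We use induction on $\eta$. First we show that active $x,y\in\Qb_\eta$ with the same trace extend to a separated pair. Consider one quadruple $(\gamma,t,v,w)$. The restrictions $x\on\gamma$ and $y\on\gamma$ have the same trace, and so by induction a common residue. By Lemmas \ref{split} and \ref{equalize} they have extensions $x_1,y_1$ which have the same trace and separate the quadruple. Then $x_1\cup x$ and $y_1\cup y$ have the same trace. Equality of traces is preserved by unions, so we can treat fewer than $\kappa$ quadruples in succession. Repeating this $\omega$ times takes care of the quadruples introduced on the way.

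(1) Let $z$ be active and let $D\in M$ be dense and open. Extend $z$ into $D$, and then find a separated pair $x,y$ below this extension. By Lemma \ref{copy}, $y$ is compatible with a member of $D\cap M$. As this applies to all extensions of $z$, $z$ is $M$-generic.

(2) We may assume that $x,y$ is a separated pair. Let $Z_x,Z_y\in M$ be subsets of $\Qb_\eta$ such that $Z_x\cap M$ and $Z_y\cap M$ consist of the conditions in $M$ incompatible with $x$ and with $y$ respectively. If there is no common residue, then $Z_x\cup Z_y$ is dense. By (1), $x$ then forces the generic filter to meet the open set $Z_y$, so $Z_y$ is dense below $x$. By Lemma \ref{copy} there is $x'\in M$, compatible with $y$, below which $Z_y$ is dense. Now $y$ has a residue below $x'$, and this residue has an extension in $Z_y\cap M$, which is absurd.
\end{proof}

\section{Proof that the preparation works}\label{verify}

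Let $G$ be $\Pb_\Theta$-generic over $V_0$, and let $V=V_0[G]$. Let $\prec$, $A_\gamma$ and $F_\gamma$ be the unions of the $\prec^p$, $a^p_\gamma$ and $f^p_\gamma$ for $p\in G$. Each $F_\gamma$ is total, because a new point can be given an unused value, and
\begin{equation}\label{colour}
t\in A_\gamma\text{ and }v<^\gamma_t w\quad\Longrightarrow\quad F_\gamma(v)\ne F_\gamma(w).
\end{equation}
A safe system in $V$ has a $\Pb_\eta$-name for some $\eta<\Theta$, and is also safe in the later intermediate models. So it equals $\langle<^\gamma_t\rangle$ for $\Theta$ many $\gamma$. By density, any given stem belongs to $A_\gamma$ for one of these $\gamma$.

\begin{lemma}
The cardinal arithmetic of Theorem \ref{preparation} and properties \textup{(A1)--(A4)} hold in $V$.
\end{lemma}

\begin{proof}
No sequences of length less than $\kappa$ are added, and (A1) is a density argument. By Proposition \ref{mainprop}(1), $\Lambda$ is regular after forcing with $\Pb_\Theta*\dot\Rb_k$. For $\delta<\Lambda$, the system in which each $<_t$ is the usual order on $\delta$ is safe, so $|\delta|\le\kappa$ by \eqref{colour}. Thus $\Lambda=\kappa^+$.

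Let $\Lambda\le\eta<\Theta$. Consider the sets $N\cap\eta$, where $N$ occurs in $G$ and $\eta\in N$. By alignment such a set is determined by $\alpha_N$, and by density these sets cover $\eta$. So $|\eta|\le\Lambda$. The functions $F_\gamma\on\kappa$ are distinct by density. With the $\Theta$-cc this gives $2^\kappa=2^\Lambda=\Theta=\kappa^{++}$.

(A2) Let $M$ be a good model containing a given $p\in\Pb_\Theta$ and names for the $\dot C_k$, and add $M\cap\Theta$ to $\Nc^p$. If $q$ extends the result and $\tau$ passes through $\alpha$ in $\prec^q$, then $(q,\tau)$ is $M$-generic and so forces $\alpha\in\dot C_k$. This proves the second assertion. For the first, let $E_j$ $(j<\kappa)$ be dense and open in $\Rb_k$. Apply the second assertion to $\bigcap_j\dot C_{E_j}$, and use (A1) and Observation \ref{denseclub}.

(A3) Suppose that $x\in\Qb_\Theta$ forces $\dot b$ to be a branch in a sort $K$ which is not one of the generic branches. Take a good $M$ containing $x$ and $\dot b$, and an active $y=(q,\upsilon)\le x$ deciding $w=\min(\dot b\setminus\alpha)$, with $w\in d^q$. By genericity $y$ forces that $\dot b\cap\alpha$ is unbounded in $\alpha$ and is not an initial segment of a generic branch. So $e(w)\ge\alpha$, and $w$ is not $\preceq^q$ any entry of $\upsilon$.

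Choose distinct $\rho_1,\rho_2\in K\cap\alpha$ whose $e$-values exceed $d^q\cap\alpha$. Add them to the forest as incomparable nodes, each having the same predecessors as $w$. Let $y_i$ be obtained by also placing $\rho_i$ below $w$ and all nodes above $w$. Then $y_1$ and $y_2$ have the same trace, and so a common residue. They decide $\rho_1\in\dot b$ in opposite ways, whereas some extension of the residue in $M$ decides it. This is a contradiction.

(A4) A tree order in the $\Qb_\Theta$-extension has a $\Qb_\eta$-name $<_T$ for some $\eta<\Theta$. The $\Qb_\eta$-extension has fewer than $\Theta$ subsets of $\Lambda$, so it is enough to show that it contains all the branches. Suppose that $x$ forces $\dot b$ to be a branch outside it. Take a good $M$ containing these objects, an active $y\le x$ forcing $w\in\dot b$ for some $w\ge\alpha$, and a residue $r\le x$ of $y$. As $\dot b$ is new, there are $v<\alpha$ and $r_1,r_2\le r$ in $M$ such that $r_1\on\eta=r_2\on\eta$, $r_1\Vdash v\in\dot b$ and $r_2\Vdash v\notin\dot b$.

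Choose $y_1\le y,r_1$ with a residue $r_1'\le r_1$. Then choose $y_2$ below $y$ and $(r_1'\on\eta)\cup r_2$, with a residue $r'_2$ below the latter. By Lemma \ref{basic}(3) the restriction of a residue is a residue of the restriction. So $r_2'\on\eta$ is a common residue of $y_1\on\eta$ and $y_2\on\eta$, which force $v<_Tw$ and $v\not<_Tw$ respectively. Extend them to $z_1,z_2\in\Qb_\eta$ with the same trace. Then $z_1\cup y$ and $z_2\cup y$ have the same trace and decide $v\in\dot b$ in opposite ways. As in (A3), this is impossible.
\end{proof}

It remains to construct the measures. The next proof uses the method of master conditions from \cite[\S6]{CDMMS}.

\begin{lemma}\label{seed}
In $V$, let $\Mb$ be a Prikry type forcing of size at most $\Theta$ with ${<}\kappa$-closed $\le^*$. Let $\dot s$ name an increasing sequence of ordinals $\le\kappa$ of length $l<\theta$. Then $\Mb$ forces that there is an ultrafilter $\Wc$ on $\mathcal P(\Sigma_l)^V$, $\kappa$-complete for sequences in $V$, such that:
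\begin{enumerate}
\item[(a)] if $s\on i$ is a stem in $V$, then $\Wc$ concentrates on its extensions;
\item[(b)] if $s(i)=\kappa$ and $E\in V$ is club in $\kappa$, then $\{t:t(i)\in E\}\in\Wc$;
\item[(c)] for each $\gamma$, if $Z^\gamma_{vw}=\{t\in\Sigma_l:v\not<^\gamma_t w\}$ is in $\Wc$ whenever $F_\gamma(v)=F_\gamma(w)$, then $A_\gamma\cap\Sigma_l\in\Wc$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $V_0$ the forcing $\Pb_\Theta*\dot\Mb$ is of Prikry type with ${<}\kappa$-closed $\le^*$, if we count all extensions in the first coordinate as direct. Choose a $2^\Theta$-supercompactness embedding $j:V^-\to V^*$ such that $j(\ell)(\kappa)$ consists of a name for this forcing and the ordinal $\Theta$. Then $j(\Lb)$ factors as $\Lb*\dot\Pb_\Theta*\dot\Mb*\dot\Lb'$, where $\Lb'$ adds no subsets of $\Theta$. Let $h*g'$ be generic over $V$ for the last two factors, and lift $j$ to
\[
j:V_0\longrightarrow V'=V^*[g][G][h][g'].
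\]
The restriction of $j$ to $(V_\Theta)^{V_0}$ is in $V'$, and $\Theta<j(\kappa)$. So $m=\bigcup j[G]$ is a condition in $j(\Pb_\Theta)$. Its coordinate $j(\gamma)$ is $(A_\gamma,j[F_\gamma])$.

Working in $V'$, where $s$ is a stem, we extend $m$ by recursion on $\gamma\in[\Lambda,\Theta)$, taking unions at limits. At step $\gamma$ we first strengthen $m\on j(\gamma)$ so that it decides $s\in j(\dot Z)$ for each nice $\Pb_\gamma$-name $\dot Z$ for a subset of $\Sigma_l$. If it now forces $s\in j(\dot Z^\gamma_{vw})$ whenever $F_\gamma(v)=F_\gamma(w)$, we add $s$ to the set of stems at coordinate $j(\gamma)$. That coordinate has not been changed before, so the result is a condition.

Force below the final $m$, lift $j$ to $V$, and let $\Wc=\{Z:s\in j(Z)\}$. This satisfies (a), (b) and (c). It is determined by $m$, so it is in $V'$. Since $\Lb'$ adds no subsets of $\Theta$, it is in $V^*[g][G][h]\subseteq V[h]$.
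\end{proof}

\begin{proof}[Proof of Theorem \ref{preparation}]
We define the $U(t,l)$ by recursion on $l$. If $|t|=l$, then $U(t,l)$ is principal.

Let $l=k+1$. If $|t|=k$, let $U(t,l)$ be given by Lemma \ref{seed} for the trivial forcing and $s=t^\frown\langle\kappa\rangle$. If $|t|<k$, define $U(t,l)$ by the formula in (U2).

Let $l$ be a limit. The measures defined so far give a forcing $\Mb_l$. Let $\dot\Wc$ be given by Lemma \ref{seed} for $\Mb_l$ and its generic sequence, and for $|t|<l$ put
\[
U(t,l)=\{Z\subseteq\Sigma_l : t\sforces Z\in\dot\Wc\}.
\]
By Lemma \ref{prikrylemma} and clauses (a) and (b) of Lemma \ref{seed}, the recursion produces a measure system.

To prove (A5), choose $\gamma$ such that the given system is $\langle<^\gamma_t\rangle$ and $t_0\in A_\gamma$. By \eqref{colour} and Lemma \ref{prikrylemma}(1), it suffices to show that $A_\gamma\cap\Sigma_l\in U(t,l)$ whenever $t\in A_\gamma$ and $|t|<l$. Note that for such $t$, coherence gives $Z^\gamma_{vw}\in U(t,l)$ whenever $F_\gamma(v)=F_\gamma(w)$.

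We use induction on $l$. If $l=k+1$, the claim follows from (c) when $|t|=k$, and then from (U2) and the induction hypothesis when $|t|<k$. If $l$ is a limit, the induction hypothesis gives $A\in\Mb_l$ with root $t$ and $A\subseteq A_\gamma$. Suppose $F_\gamma(v)=F_\gamma(w)$. Every $t'\in A$ satisfies $t'\sforces Z^\gamma_{vw}\in\dot\Wc$, so no extension of $A$ forces the opposite. By (c), $A$ forces $A_\gamma\cap\Sigma_l\in\dot\Wc$.
\end{proof}

\section{Adding branches along the generic sequence}\label{threads}

From now on the ground model is a model $V$ as in Theorem \ref{preparation}, and $s$ is $\Mb_\theta$-generic over $V$.

\begin{lemma}\label{maps}
For $i<\theta$ and $\xi<\kappa$ there are maps $\pi^i_\xi$, taking $S_\theta$ into $S_i$ and $T^0_i$ into $T^1_i$, with $\pi^i_\xi(\sigma)>\sigma$ and the following properties.
\begin{enumerate}
\item If $\rho\prec\sigma$, then $\pi^i_\xi(\rho)\prec\pi^i_\xi(\sigma)$ for club many $\xi$.
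\item If $\rho,\sigma\in T^0_i$ are incomparable, so are their images for club many $\xi$.
\item Suppose that $\delta$ is \emph{closed}, meaning closed under all these maps, and that all predecessors of $\sigma\in S_\theta$ are less than $\delta$. If $e(\sigma)=\delta$ and $i<c(\sigma)$, then $e(\pi^i_\xi(\sigma))=\delta$. If $\cf\delta=\kappa$ and $i\ge c(\sigma)$, then $e(\pi^i_\xi(\sigma))<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$. We define $\pi_\xi(\sigma)=\pi^i_\xi(\sigma)$ by recursion on $\sigma$. Write $\sigma$ as an increasing continuous union of sets $I_\xi$ $(\xi<\kappa)$ of size less than $\kappa$. Let $Z=\{\pi_\xi(\rho):\rho\in I_\xi,\ \rho\prec\sigma\}$. If $\sigma\in T^0_i$ let $Y=\{\pi_\xi(\rho):\rho\in I_\xi\cap T^0_i,\ \rho\not\prec\sigma\}$, and otherwise let $Y=\emptyset$. If $Z$ is not a chain, or $Y$ meets its downward closure, replace both sets by $\emptyset$.

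By (A1), choose $\pi_\xi(\sigma)$ above all of $Z$ and above no member of $Y$, and greater as an ordinal than $\sigma$ and all earlier values of $\pi_\xi$. If $\sigma\in S_\theta$, let its $e$-value be $e(\sigma)$ when $i<c(\sigma)$ and $Z\subseteq e(\sigma)$, and $\ssup Z$ otherwise. This gives (3).

Clauses (1) and (2) follow by induction on the larger node $\sigma$. For club many $\xi$ their conclusions hold for all pairs from $I_\xi$, and for these $\xi$ the sets $Z$ and $Y$ are not replaced.
\end{proof}

Let $\tau\in\Rb_k$ and let $t$ be a stem with $|t|\ge k$. Define $\tau^t\in\Rb_{|t|}$ by
\[
\tau^t(S_i)=\pi^i_{t(i)}(\tau(S_\theta)),\qquad \tau^t(T^1_i)=\pi^i_{t(i)}(\tau(T^0_i))\qquad(k\le i<|t|),
\]
letting $\tau^t$ agree with $\tau$ on the other sorts in $\Kc_{|t|}$. If $t\subseteq t'$ then $(\tau^t)^{t'}=\tau^{t'}$.

\begin{definition}
In $V[s]$ let $\Rb=\bigcup_{k<\theta}\Rb_k^V$. For $p\in\Rb_k$ and $k\le l<\theta$ write $p[l]=p^{s\on l}$. We say that $q$ \emph{extends} $p$ if $p[l]\preceq q[l]$ for all large $l$. For $\tau\in\Rb_{|t|}$, we write $(t,\tau)\sforces\varphi$ if $t\sforces$ ``$\tau\Vdash_\Rb\varphi$''.
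\end{definition}

This is a preorder of size $\Lambda$, in which $p$ is equivalent to each $p[l]$. When a member of $\Rb_l$ such as $p[l]$ is said to force something about an $\Rb_l$-name, the forcing is that of $\Rb_l$ over $V$.

\begin{lemma}\label{transfer}
Let $\tau,\tau'\in\Rb_{|t|}$.
\begin{enumerate}
\item If $\tau\preceq\tau'$, then $\tau^{t'}\preceq(\tau')^{t'}$ for almost all $t'\supseteq t$.
\item If $(t,\tau)\sforces\varphi$, then $(t,\tau')\sforces\varphi$ for all $\tau'\succeq\tau$, and $(t',\tau^{t'})\sforces\varphi$ for almost all $t'\supseteq t$.
\item If $p\Vdash_\Rb\varphi$ in $V[s]$, then $(s\on l,p[l])\sforces\varphi$ for all large $l$.
\item If $t\sforces$ ``$\tau$ and $\tau'$ are compatible in $\Rb$'', then $\tau(K)$ and $\tau'(K)$ are comparable for all $K\in\Kc_{|t|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (1) follows from Lemma \ref{maps}(1) by intersecting $\theta$ clubs. Clauses (2) and (3) follow from (1) and the equivalence of $p$ with $p[l]$. For (4), note that entries in the sorts $S_i$ and $T^1_i$ never change. By Lemma \ref{maps}(2), incomparable entries in $T^0_i$ give incomparable entries in $T^1_i$ for almost all $t'$ of length $i+1$.
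\end{proof}

\begin{lemma}\label{fusion}
Let $\Gamma\subseteq\Lambda$ be an unbounded set of closed ordinals, and let $\tau\in\Rb_{|t|}$. There are $\upsilon\succeq\tau$ and an increasing sequence $\langle\delta_l:l<\theta\rangle$ from $\Gamma$ such that, for almost all $t'\supseteq t$, $\upsilon^{t'}$ passes through $\delta_l$ for every $l\ge|t'|$.
\end{lemma}

\begin{proof}
By (A1), choose recursively $\delta_l\in\Gamma$ and, for each wide $K\in\Kc_{|t|}$, an increasing chain of nodes $o_l(K)$ above $\tau(K)$, with $e(o_l(K))=\delta_l$ and $c(o_l(S_\theta))=l$. Let the wide entries of $\upsilon$ bound these chains, and let the thin entries extend those of $\tau$ and exceed all the $\delta_l$. For almost all $t'$ the following holds whenever $|t|\le i<|t'|\le l$: the node $\pi^i_{t'(i)}(o_l(S_\theta))$ lies below $\upsilon^{t'}(S_i)$. By Lemma \ref{maps}(3) its $e$-value is $\delta_l$.
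\end{proof}

\begin{corollary}\label{distributive}
\begin{enumerate}
\item Suppose that $\langle E_t\rangle\in V$, where $E_t\subseteq\Rb_{|t|}$ is dense and open for each stem $t$. Then the set of $p$ such that $p[l]\in E_{s\on l}$ for all large $l$ is dense and open in $\Rb$.
\item $\Rb$ adds no $\kappa$-sequences of ordinals to $V[s]$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By (A2) and Observation \ref{denseclub} there is an unbounded set $\Gamma$ of closed ordinals such that, for each $t$, every member of $\Rb_{|t|}$ passing through a point of $\Gamma$ is in $E_t$. Now use Lemma \ref{fusion} and a density argument in $\Mb_\theta$.

(2) Let $\dot D_j$ $(j<\kappa)$ be $\Mb_\theta$-names for dense open sets. Let $E_t$ be the set of $\tau$ such that, for each $j$, either $t\sforces\tau\in\dot D_j$ or no $\tau'\succeq\tau$ has this property. It is dense and open by (A2) and Lemma \ref{transfer}(1). Let $p$ be as in (1), and let $q\in D_j$ extend $p$. For all large $l$ we have $q[l]\succeq p[l]$ and $s\on l\sforces q[l]\in\dot D_j$, and therefore $s\on l\sforces p[l]\in\dot D_j$. It follows that $p\in D_j$.
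\end{proof}

Let $H$ be $\Rb$-generic over $V[s]$. For $i\le\theta$, let $H_i$ be the downward closure of the set of entries in $S_i$ of members of $H$. This is a branch. Given an unbounded set $\Gamma\in V$ of closed ordinals, let $C(\Gamma)$ consist of $0$ and those $\delta>0$ with the following property: for each $l<\theta$ there are cofinally many $\delta'\in\Gamma\cap\delta$ such that $H_\theta$ and all the $H_i$ with $i<l$ contain a node with $e$-value $\delta'$.

\begin{lemma}\label{club}
Let $C=C(\Gamma)$.
\begin{enumerate}
\item For each $t$, $\tau\in\Rb_{|t|}$ and $\beta<\Lambda$ there are $\upsilon\succeq\tau$ and $\delta>\beta$ with $(t,\upsilon)\sforces\delta\in\dot C$. So $C$ is club in $\Lambda$.
\item If $0<\delta\in C$ and all entries of $p\in H$ are at least $\delta$, then each $p[l]$ passes through cofinally many members of $\Gamma\cap\delta$.
\item No member of $C$ has cofinality $\kappa$ in $V$.
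\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{fusion} to $\Gamma\setminus\beta$ and let $\delta=\sup_l\delta_l$. Clause (2) is immediate from the definitions.

For (3), suppose that $\delta\in C$ has cofinality $\kappa$ in $V$. Then $\delta$ is closed. Let $\sigma=\min(H_\theta\setminus\delta)$, and choose $p\in H$ with $\sigma\preceq p(S_\theta)$. For large $i$ we have $i\ge c(\sigma)$ and $\pi^i_{s(i)}(\sigma)\in H_i$. This node exceeds $\delta$, and by Lemma \ref{maps}(3) its $e$-value is less than $\delta$. So $H_i\cap\delta$ is bounded in $\delta$. But if $H_i$ contains nodes with $e$-values $\delta'<\delta''$, the first of them lies in $[\delta',\delta'')$. Hence $\delta\notin C$, a contradiction.
\end{proof}

\section{Proof that the trees are special}\label{special}

Fix an $\Mb_\theta*\dot\Rb$-name $<_T$ for a tree order on $\Lambda$. We approximate it in the extensions of $V$ by the $\Rb_k$.

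Let $t$ be a stem and let $B$ be $\Rb_{|t|}$-generic over $V$. Write $t\Vdash_B\varphi$ if $(t,\tau)\sforces\varphi$ for some $\tau\in B$. In $V[B]$ we define the following objects.
\begin{itemize}
\item $T_t$ is the tree order in which $y$ is below $x$ if and only if $t\Vdash_B y<_Tx$.
\item $\langle b_{t,i}:i<\Lambda\rangle$ lists the branches of $T_t$ and the empty set, possibly with repetitions. This is possible by (A4). We fix names $\dot b_{t,i}$ for all $t$ and $i$.
\item For $|t|\le l<\theta$ and $\beta<\Lambda$, $L_{t,l,\beta}$ is the set of $y$ such that for some $\tau\in B$,
\[
\{t'\in\Sigma_l : \tau^{t'}\Vdash y\in\dot b_{t',i}\text{ for some }i<\beta\}\in U(t,l).
\]
By Lemma \ref{transfer}, any stronger $\tau$ is also a witness, and $L_{t,l,\beta}$ is downward closed in $T_t$.
\item $C_t$ is the club of $\delta$ such that for all $i,i',\beta<\delta$ and all $l$:
\begin{enumerate}
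\item[(C1)] either $b_{t,i}=b_{t,i'}$ or $b_{t,i}\cap b_{t,i'}\subseteq\delta$;
\item[(C2)] either $b_{t,i}\subseteq L_{t,l,\beta}$ or $b_{t,i}\cap L_{t,l,\beta}\subseteq\delta$.
\end{enumerate}
\end{itemize}
By (A2) there is an unbounded set $\Gamma\in V$ of closed ordinals such that, for all $t$ and all $\delta\in\Gamma$, each $\tau\in\Rb_{|t|}$ passing through $\delta$ forces $\delta\in\dot C_t$. Let $C=C(\Gamma)$. By Lemma \ref{club}(2):
\begin{equation}\label{reflect}
\begin{gathered}
\text{if $0<\delta\in C$ and all entries of $p\in H$ are at least $\delta$,}\\
\text{then $p[l]\Vdash\delta\in\dot C_{s\on l}$ whenever $p[l]$ is defined.}
\end{gathered}
\end{equation}

\begin{proposition}\label{fewbranches}
In $V[s][H]$, $<_T$ has at most $\Lambda$ branches.
\end{proposition}

\begin{proof}
Let $b$ be a branch, with a name $\dot b$ which is forced to be a branch or empty. Let $\dot c_t$ be the $\Rb_{|t|}$-name for $\{y:t\Vdash_By\in\dot b\}$, which is a downward closed chain in $T_t$. By Lemma \ref{transfer}(3), for each $y$ there is $q\in H$ such that for all large $l$, $q[l]$ decides $y\in\dot c_{s\on l}$ in accordance with the truth value of $y\in b$.

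By Corollary \ref{distributive} there is $p\in H$ such that for all large $l$, $p[l]$ either forces a specific bound for $\dot c_{s\on l}$ or forces $\dot c_{s\on l}=\dot b_{s\on l,i_l}$ for some $i_l$. As $b$ is unbounded, the second alternative holds for an unbounded set $J$ of $l<\theta$. Choose $\delta\in C$ above all the $i_l$, and $x\in b\setminus\delta$. Extend $p$ within $H$ so that its entries are at least $\delta$ and $p[l]\Vdash x\in\dot c_{s\on l}$ for all large $l$.

For large $l\in J$ let $i(l)$ be the least $i$ with $p[l]\Vdash x\in\dot b_{s\on l,i}$. By \eqref{reflect} and (C1), $p[l]\Vdash\dot c_{s\on l}=\dot b_{s\on l,i(l)}$. Thus $b$ is the set of $y$ such that, for some $q\in H$, $q[l]\Vdash y\in\dot b_{s\on l,i(l)}$ for all large $l\in J$. So $b$ is determined by the triple $(p,x,J)$, and there are only $\Lambda$ such triples.
\end{proof}

Assume from now on that $<_T$ is forced to have no branch. In the spirit of Baumgartner's argument \cite{Baum}, we remove a final segment from each branch of $T_t$. In $V[B]$, let $Y_t$ be the set of $x$ for which there is $\delta$ such that
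\[
t\Vdash_B\delta=\max(\dot C\cap(x+1))\qquad\text{and}\qquad x\notin\textstyle\bigcup_{i<\delta}b_{t,i}.
\]

\begin{lemma}\label{nochain}
In $V[B]$, $Y_t$ contains no unbounded chain of $T_t$.
\end{lemma}

\begin{proof}
Such a chain would be contained in some $b_{t,i}$. By Lemma \ref{club}(1) and genericity there is $\delta>i$ with $t\Vdash_B\delta\in\dot C$. Then $Y_t\cap b_{t,i}\subseteq\delta$.
\end{proof}

The next lemma says that each node is removed only boundedly often. It plays the part of the intersection theorem for iterated ultrapowers \cite{Deh}: branches which appear at cofinally many stages fit together to give a branch in the final model.

\begin{lemma}\label{key}
For each $x<\Lambda$ there is $p\in H$ such that $p[l]\Vdash x\in\dot Y_{s\on l}$ for all large $l$.
\end{lemma}

\begin{proof}
Let $\delta=\max(C\cap(x+1))$. By Corollary \ref{distributive}, choose $p\in H$ which forces this, has all entries above $x$, and is such that for all large $l$, $p[l]$ decides $x\in\dot b_{s\on l,i}$ for every $i<\delta$. Let
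\[
J=\{l<\theta : p[l]\Vdash x\in\dot b_{s\on l,i}\text{ for some }i<\delta\}.
\]
If $J$ is bounded we are done, by Lemma \ref{transfer}(3). Suppose that it is unbounded. Then $\delta>0$, and $\cf^V\delta<\kappa$ by Lemma \ref{club}(3).

We have $J\in V$. Choose $A$ in the generic filter on $\Mb_\theta$ which forces these facts about $p$, $\delta$ and $J$, and whose root is long enough for $p^t$ to be defined for $t\in A$. By \eqref{reflect}, $p^t\Vdash\delta\in\dot C_t$ for all $t\in A$. If also $|t|\in J$, choose $i(t)<\delta$ with $p^t\Vdash x\in\dot b_{t,i(t)}$. Let $\dot Z$ name
\[
\{y : \text{for some }q\in H,\ q[l]\Vdash y\in\dot b_{s\on l,\,i(s\on l)}\text{ for all large }l\in J\}.
\]
We reach a contradiction by showing that $(A,p)$ forces $\dot Z$ to be an unbounded chain in $<_T$.

Let $y<y'$ be in $Z$, and take a common witness $q\in H$ which decides $y<_Ty'$. For large $l\in J$, $q[l]$ forces that $y$ is below $y'$ in $T_{s\on l}$. By Lemma \ref{transfer}(3), $q$ cannot force $y\not<_Ty'$. So $Z$ is a chain.

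To see that $Z$ is unbounded, fix $\zeta\in[x,\Lambda)$ and an extension of $(A,p)$. Extending further, we may assume that it is $(A',\tau)$, where the root $t$ of $A'$ has $|t|\in J$ and $p^t\preceq\tau\in\Rb_{|t|}$. The measures are $\kappa$-complete and $\cf\delta<\kappa$. So for each $l\in J\setminus|t|$ there is $\beta_l<\delta$ such that $i(t')<\beta_l$ for $U(t,l)$-almost all $t'$.

Let $B\ni\tau$ be $\Rb_{|t|}$-generic over $V$, and let $b=b_{t,i(t)}$. Then $x\in b$, $\delta\in C_t$, and $p^t$ witnesses that $x\in L_{t,l,\beta_l}$. As $x\ge\delta$, (C2) gives $b\subseteq L_{t,l,\beta_l}$ for all $l\in J\setminus|t|$. Choose $y\in b$ with $y>\zeta$. By (A2) there is a single $\upsilon\succeq\tau$ in $B$ such that $(t,\upsilon)\sforces x<_Ty$ and $\upsilon$ witnesses $y\in L_{t,l,\beta_l}$ for all these $l$.

By Lemma \ref{transfer}, the following hold for almost all $t'\supseteq t$ with $|t'|\in J$:
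\begin{itemize}
\item $\upsilon^{t'}\succeq p^{t'}$, so $\upsilon^{t'}$ forces $\delta\in\dot C_{t'}$ and $x\in\dot b_{t',i(t')}$;
\item $\upsilon^{t'}$ forces that $x$ is below $y$ in $T_{t'}$;
\item $\upsilon^{t'}\Vdash y\in\dot b_{t',i}$ for some $i<\delta$.
\end{itemize}
The two branches are forced to share the node $x\ge\delta$, and so by (C1) to be equal. Hence $\upsilon^{t'}\Vdash y\in\dot b_{t',i(t')}$. By Lemma \ref{prikrylemma}(1), some $A''\le^*A'$ has the property that this holds for all $t'\in A''$ with $|t'|\in J$, and forces that $\upsilon$ extends $\tau$. Then $(A'',\upsilon)\Vdash y\in\dot Z$.
\end{proof}

\begin{proposition}\label{isspecial}
In $V[s][H]$, $<_T$ is special.
\end{proposition}

\begin{proof}
We first turn the $\Rb$-name $<_T$ into a tree in $V[s]$. There, let $D_x$ be the set of $p\in\Rb$ which decide $<_T$ on $x+1$ and satisfy the following for each $y\le x$: for all large $l$, the entries of $p[l]$ are at least $y$ and $p[l]\Vdash y\in\dot Y_{s\on l}$. These sets are open and decrease as $x$ increases. They are dense by Lemma \ref{key} and Corollary \ref{distributive}.

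Enumerate $\Rb$ as $\langle q_\nu:\nu<\Lambda\rangle$. A \emph{vertex} is a triple $(x,\beta,a)$ such that:
\begin{itemize}
\item $x,\beta<\Lambda$, and some condition forces $a=\{\nu<\beta:q_\nu\in\dot H\}$;
\item $q_\nu\in D_x$ for some $\nu\in a$, and $\beta$ is the successor of the least such $\nu$.
\end{itemize}
We call this $q_\nu$ the \emph{witness} of the vertex. Put $(y,\beta',a')\lhd(x,\beta,a)$ if $\beta'\le\beta$, $a'=a\cap\beta'$, and the witness of $(x,\beta,a)$ forces $y<_Tx$. In this case the two witnesses are compatible. The predecessors of a vertex correspond, in an order preserving way, to the $y$ which its witness forces to be below $x$. There are $\Lambda$ vertices, so we may identify $\lhd$ with a tree order on $\Lambda$, and we fix names for all of this.

By distributivity, each $x$ has a unique vertex $\zeta(x)=(x,\beta,a)$ in which $a$ agrees with $H$. If $y<_Tx$ then $\zeta(y)\lhd\zeta(x)$.

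In $V$, let $X_t$ be the set of $\zeta<\Lambda$ for which there are $x<\Lambda$ and $\rho\in\Rb_{|t|}$ such that the entries of $\rho$ are at least $x$, $\rho\Vdash x\in\dot Y_t$, and
\[
t\sforces\text{``$\zeta$ has first coordinate $x$, and its witness is equivalent to $\rho$''}.
\]
If $q$ is the witness of $\zeta(x)$, then $\rho=q[l]$ shows that $\zeta(x)\in X_{s\on l}$ for all large $l$.

Fix a stem $t_0$. For $t\supseteq t_0$, put $\zeta<_t\zeta'$ if $t\sforces\zeta\lhd\zeta'$ and $\zeta,\zeta'\in X_{t\on l}$ whenever $|t_0|\le l\le|t|$. For other $t$ let $<_t$ be empty. This is a system. It is coherent by Lemma \ref{prikrylemma} and (U3).

We claim that it is safe. Suppose that $B$ is $\Rb_k$-generic and that $V[B]$ contains an unbounded $<_t$-chain. For $\zeta$ in the chain let $x_\zeta,\rho_\zeta$ witness $\zeta\in X_t$. If $\zeta<_t\zeta'$, then $(t,\rho_{\zeta'})\sforces x_\zeta<_Tx_{\zeta'}$, and $t\sforces$ ``$\rho_\zeta$ and $\rho_{\zeta'}$ are compatible''. So the $x_\zeta$ are unbounded in $\Lambda$. By Lemma \ref{transfer}(4), for each $K\in\Kc_{|t|}$ the nodes $\rho_\zeta(K)$ form an unbounded chain. By (A3), $\Kc_{|t|}\subseteq\Kc_k$, so $k=|t|$ and each $\rho_\zeta$ is in $B$. But then the $x_\zeta$ form an unbounded chain of $T_t$ inside $Y_t$, contrary to Lemma \ref{nochain}.

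For each $t_0$, let $F^{t_0}$ and $A^{t_0}$ be given by (A5) for this system. By density, $A^{s\on l}$ is in the generic filter for unboundedly many $l$. For $x<\Lambda$, choose such an $l=l(x)$ so large that $\zeta(x)\in X_{s\on l'}$ for all $l'\ge l$. Colour $x$ by the pair
\[
\bigl(l(x),\,F^{s\on l(x)}(\zeta(x))\bigr)\in\theta\times\kappa.
\]
Suppose that $y<_Tx$ and $l(y)=l(x)=l$. For large $l'$ we have $s\on l'\in A^{s\on l}$ and $s\on l'\sforces\zeta(y)\lhd\zeta(x)$. So $\zeta(y)<_{s\on l'}\zeta(x)$ in the system attached to $s\on l$, and the colours of $y$ and $x$ differ. Each colour class is therefore an antichain.
\end{proof}

\begin{theorem}\label{main}
Suppose that $\kappa<\Lambda$ are supercompact, that there is an inaccessible cardinal above $\Lambda$, and that $\theta<\kappa$ is an infinite regular cardinal. There is a forcing extension in which $\kappa$ is a strong limit cardinal of cofinality $\theta$, $2^\kappa=\kappa^{++}$, there is a $\kappa^+$-Aronszajn tree, and
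\begin{enumerate}
\item every tree of size $\kappa^+$ with no chain of size $\kappa^+$ is special;
\item every tree of size and height $\kappa^+$ has at most $\kappa^+$ cofinal branches.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be given by Theorem \ref{preparation}, and consider $V[s][H]$. The forcing $\Mb_\theta$ preserves cardinals and makes $\kappa$ a strong limit of cofinality $\theta$. The forcing $\Rb$ has size $\Lambda=\kappa^+$ and adds no $\kappa$-sequences, so it preserves cardinals and cofinalities. The two-step iteration is $\Theta$-cc and has a dense subset of size $\Theta$, so $2^\kappa=\Theta=\kappa^{++}$.

Since $\kappa$ is inaccessible in $V$, Specker's theorem \cite{Specker} gives a special $\kappa^+$-Aronszajn tree in $V$. It remains special, and hence Aronszajn, in $V[s][H]$.

The trees in (1) and (2) are isomorphic to tree orders on $\Lambda$. Proposition \ref{fewbranches} gives (2). A tree order with no branch has a name which is forced to be a tree order with no branch, so Proposition \ref{isspecial} gives (1).
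\end{proof}

\begin{thebibliography}{99}

\bibitem{Baum} J. E. Baumgartner, \emph{Applications of the proper forcing axiom}, in: Handbook of Set-Theoretic Topology, North-Holland, 1984, 913--959.

\bibitem{BMR} J. Baumgartner, J. Malitz and W. Reinhardt, \emph{Embedding trees in the rationals}, Proc. Nat. Acad. Sci. U.S.A. 67 (1970).

\bibitem{BDS} S. Ben-David and S. Shelah, \emph{Non-special Aronszajn trees on $\aleph_{\omega+1}$}, Israel J. Math. 53 (1986), 93--96.

\bibitem{BNG} O. Ben-Neria and T. Gilton, \emph{Club stationary reflection and the special Aronszajn tree property}, arXiv:2101.07703.

\bibitem{BR1} A. M. Brodsky and A. Rinot, \emph{Distributive Aronszajn trees}, Fund. Math. 245 (2019).

\bibitem{BR2} A. M. Brodsky and A. Rinot, \emph{More notions of forcing add a Souslin tree}, Notre Dame J. Form. Log. 60 (2019).

\bibitem{CDMMS} J. Cummings, M. D\v zamonja, M. Magidor, C. Morgan and S. Shelah, \emph{A framework for forcing constructions at successors of singular cardinals}, Trans. Amer. Math. Soc. 369 (2017).

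\bibitem{Deh} P. Dehornoy, \emph{Iterated ultrapowers and Prikry forcing}, Ann. Math. Logic 15 (1978).

\bibitem{DS} M. D\v zamonja and S. Shelah, \emph{Universal graphs at the successor of a singular cardinal}, J. Symbolic Logic 68 (2003).

\bibitem{Gitik86} M. Gitik, \emph{Changing cofinalities and the nonstationary ideal}, Israel J. Math. 56 (1986).

\bibitem{GitikH} M. Gitik, \emph{Prikry-type forcings}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{GiSh} M. Gitik and S. Shelah, \emph{On certain indestructibility of strong cardinals and a question of Hajnal and Shelah}, Arch. Math. Logic 28 (1989).

\bibitem{GH} M. Golshani and Y. Hayut, \emph{The special Aronszajn tree property}, J. Math. Log. 20 (2020).

\bibitem{GoSh} M. Golshani and S. Shelah, \emph{Specializing trees and answer to a question of Williams}, J. Math. Log. 21 (2021).

\bibitem{HU} Y. Hayut and S. Unger, \emph{Stationary reflection}, J. Symbolic Logic 85 (2020).

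\bibitem{LT} P. Larson and S. Todor\v cevi\'c, \emph{Kat\v etov's problem}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{Laver} R. Laver, \emph{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. 29 (1978).

\bibitem{LS} R. Laver and S. Shelah, \emph{The $\aleph_2$-Souslin hypothesis}, Trans. Amer. Math. Soc. 264 (1981).

\bibitem{Magidor} M. Magidor, \emph{On the role of supercompact and extendible cardinals in logic}, Israel J. Math. 10 (1971).

\bibitem{MS} M. Magidor and S. Shelah, \emph{The tree property at successors of singular cardinals}, Arch. Math. Logic 35 (1996).

\bibitem{Neeman} I. Neeman, \emph{Forcing with sequences of models of two types}, Notre Dame J. Form. Log. 55 (2014).

\bibitem{Specker} E. Specker, \emph{Sur un probl\`eme de Sikorski}, Colloq. Math. 2 (1949).

\bibitem{Ten} S. Tennenbaum, \emph{Souslin's problem}, Proc. Nat. Acad. Sci. U.S.A. 59 (1968).

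\end{thebibliography}

\end{document}
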